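\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\rep}{\mathrm{rep}}
\newcommand{\Eval}{\textsc{Eval}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mF}{\mathcal{F}}
\renewcommand{\epsilon}{\varepsilon}

\title{Tight Bounds for Local Computation Algorithms\\ with Limited Adaptivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Local Computation Algorithms (LCAs) that make their queries in $k$ rounds. Azarmehr, Behnezhad, Ghafari, and Sudan (FOCS'25) proved that when $k=1$, approximate maximum matching, approximate minimum vertex cover, and maximal independent set (MIS) all require $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries on graphs of maximum degree $\Delta$. Their result leaves a gap for MIS and does not cover two or more rounds.

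We determine the tradeoff between rounds and queries for every $k$, up to constant factors in the exponent. The query complexity of constant-approximate matching and vertex cover is
\[
\Delta^{\Theta\left(1+\frac{\log\Delta}{\log\log\Delta\,\cdot\,\log 2k}\right)}.
\]
MIS and maximal matching require $\Delta^{\Omega(1+\log\Delta/\log 2k)}$ queries. This holds even if a $1/\Delta$ fraction of the graph may be left undecided, and for that version we give a matching algorithm. In particular, the non-adaptive lower bound for MIS rises to the optimal $\Delta^{\Omega(\log\Delta)}$, and every $\poly(\Delta)$-query LCA for MIS needs $\Delta^{\Omega(1)}$ rounds.

All of our lower bounds come from one search game on a randomly labeled tree, which we analyze by measuring the numbers of queries per round in an $\ell_p$ quasi-norm with $p<1$.
\end{abstract}

\section{Introduction}

A Local Computation Algorithm (LCA) \cite{RTVX11,ARVX12} gives access to a solution of a graph problem one vertex or edge at a time. It answers each prompt after a few queries to the adjacency lists, and all of its answers must agree with a single solution.

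There are two very different ways to build LCAs for matching, vertex cover, and maximal independent set (MIS). The first, due to Parnas and Ron \cite{PR07}, collects a ball around the prompt and simulates a distributed algorithm on it. This is non-adaptive. It costs $\Delta^{O(\log\Delta/\log\log\Delta)}$ queries for constant approximations of matching and vertex cover \cite{BCS17,BCGS17}, and $\Delta^{O(\log\Delta)}$ queries for an almost maximal independent set \cite{Gha16}. The second explores the graph recursively and lets each answer guide the next query. This brings the dependence on $\Delta$ down to a polynomial \cite{YYI09,KMNT20,Gha22}.

Azarmehr, Behnezhad, Ghafari, and Sudan \cite{ABGS25} showed that some adaptivity is necessary for this saving. They proved that non-adaptive LCAs need $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ queries for all three problems. To our knowledge, this is the strongest bound known. It is tight for the two approximation problems, but falls short for MIS by a factor of $\log\log\Delta$ in the exponent.

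\paragraph{$k$-round LCAs:} A non-adaptive LCA commits to a tree of queries before seeing any answer. A \emph{$k$-round} LCA does this $k$ times. In each round it may attach query trees to any vertices found so far, and it sees the answers when the round ends (Definition~\ref{def:lca}). How many rounds does it take to reach polynomial query complexity, and what can be done with fewer?

\subsection{Why Rounds of Adaptivity Matter}

The number of rounds measures how long an LCA must wait on its own queries. A lower bound for one round leaves open that two rounds, or $\log\Delta$ rounds, are as good as full adaptivity. The latter is a natural guess, since the underlying distributed algorithms take only $O(\log\Delta)$ steps. Rounds are a standard resource in property testing \cite{CG18}. For the related problem of estimating the matching size, Shah \cite{Sha26} proved non-adaptive lower bounds and left the case of two or more rounds open.

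\subsection{Our Main Contribution}

We prove that the exponent decreases only with the \emph{logarithm} of the number of rounds. Both theorems below hold for all sufficiently large $\Delta$ and all $k\ge1$, with absolute constants in the exponents.

\begin{theorem}\label{thm:approx}
Any $k$-round LCA that computes a $(\log\Delta)$-approximate maximum matching or minimum vertex cover with constant probability requires
\[
\Delta^{\Omega\left(1+\frac{\log\Delta}{\log\log\Delta\,\cdot\,\log 2k}\right)}
\]
queries. Conversely, there are $k$-round LCAs with the same bound, $O(\cdot)$ replacing $\Omega(\cdot)$, that compute a $3$-approximate maximum matching and a $7$-approximate minimum vertex cover with probability $0.9$.
\end{theorem}

Call an independent set \emph{almost maximal} if it dominates all but a $1/\Delta$ fraction of the non-isolated vertices. Call a matching \emph{almost maximal} if it touches all but a $1/\Delta$ fraction of the edges.

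\begin{theorem}\label{thm:maximal}
Any $k$-round LCA that computes a maximal independent set or a maximal matching with constant probability requires
\[
\Delta^{\Omega\left(1+\frac{\log\Delta}{\log 2k}\right)}
\]
queries, even if the output only has to be almost maximal. Conversely, there are $k$-round LCAs with $\Delta^{O(1+\log\Delta/\log 2k)}$ queries that compute an almost maximal independent set and an almost maximal matching with probability $0.9$.
\end{theorem}

Thus the bound of \cite{ABGS25} survives any constant number of rounds, and for MIS it improves to $\Delta^{\Omega(\log\Delta)}$. Polynomial query complexity takes $\Delta^{\Theta(1/\log\log\Delta)}$ rounds for the approximation problems and $\Delta^{\Theta(1)}$ rounds for the almost maximal ones. Each lower bound holds as soon as the number of vertices $n$ exceeds a fixed power of that bound.

Our algorithms do not achieve exact maximality, which is known to require a dependence on $n$. For constant $k$, Theorem~\ref{thm:maximal} is nevertheless tight for exact MIS whenever $\log\Delta\ge\poly(\log\log n)$, a range that includes our hard instances. This follows by applying \cite{PR07} to the $(O(\log\Delta)+\poly(\log\log n))$-round distributed algorithm of \cite{Gha16,RG20}. For growing $k$, we do not determine the additional cost of exact maximality.

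\subsection{Perspective: Relation to Earlier Techniques}

The proof in \cite{ABGS25} adds a dummy cluster to the construction of Kuhn, Moscibroda, and Wattenhofer \cite{KMW16}. It shows that a walk can identify its starting point only if it contains a subsequence of rare edge labels, and then takes a union bound over the fixed query tree. We use both the dummy cluster and the subsequence idea. The union bound, however, fails with two rounds, because an algorithm can learn which edges are rare and spend its later queries behind them.

For MIS there is a second obstacle. The instance of \cite{KMW16} is hard because of approximation, so it cannot give an exponent above $\log\Delta/\log\log\Delta$. Khoury and Schild \cite{KS25} proved an $\Omega(\log\Delta)$ distributed lower bound for maximal matching, later simplified in \cite{BCDO25}, but they use round elimination, and we need an indistinguishability argument. We obtain one by adapting the unfold-and-mix construction of G\"o\"os, Hirvonen, and Suomela \cite{GHS14} for maximal fractional matchings. Our instance for the approximation problems is a simplified relative of \cite{KMW16}, close in spirit to the degree padding of Kapralov, Mitrovi\'c, Norouzi-Fard, and Tardos \cite{KMNT20}.

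On the algorithmic side, we use a variant of Ghaffari's sparsified MIS algorithm \cite{Gha22}, with the larger step size of \cite{BCGS17}, and simulate it in phases as in \cite{GU19}. What is new there is a schedule that fits $h$ phases into $2^{h-1}$ rounds.

\section{Technical Overview}

In our hard instances, each step of a walk carries a hidden label, which is at least $i$ with probability $c^{-i}$. Two vertices that a correct algorithm must treat differently can be told apart only by a walk of \emph{rank} about $L$. This means that the walk contains, in order, labels of size at least $L,L-1,\dots,1$. For the approximation problems, $c=\poly(\log\Delta)$ and $L=\Theta(\log\Delta/\log\log\Delta)$. For the maximal problems, $c=2$ and $L=\Theta(\log\Delta)$.

\paragraph{Step 1: What adaptivity can do.} A walk of rank $m+s$ begins with $s$ labels above $m$ and continues with a walk of rank $m$. Guessing the first part costs a factor of $c^{\Theta(s^2)}$. The alternative is to recognize large labels before following them, which itself requires finding walks of rank about $m$. So every $s$ levels either multiply the queries by $c^{\Theta(s^2)}$ or double the rounds. This suggests the exponent $L/\log 2k$.

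\paragraph{Step 2 (main challenge): Ruling out everything else.} An algorithm may spread its queries unevenly over rounds and over subtrees. Let $b_t$ be its expected number of queries in round $t$. We give that round the duration $b_t^{1/\alpha}$, where $\alpha\approx s^2\log c$, and cut the execution at a fixed fraction of the total duration. The algorithm is unlikely to recognize large labels before the cut. If it does not, only a $2^{-\alpha}$ fraction of its early queries land behind such labels, and the useful duration shrinks by a constant factor. The quantity $(\sum_t b_t^{1/\alpha})^\alpha$ is superadditive, so this loss can be summed over subtrees and the argument can be repeated.

\paragraph{Step 3: Maximality.} Loops in the cluster graph force a maximal matching to saturate almost every vertex. We start with two clusters whose loops must be used at different rates. We then repeatedly turn half of the remaining loop edges into edges between clusters that look alike. Saturation passes a constant fraction of the discrepancy on to a pair of clusters that is one rank harder to distinguish. This can go on for $\Theta(\log\Delta)$ stages.

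\paragraph{Paper Organization.} Section~\ref{sec:prelim} defines the model and Section~\ref{sec:construction} the instances. Section~\ref{sec:matching} proves the indistinguishability lemma and the bound for maximum matching. Sections~\ref{sec:vc} and~\ref{sec:maximal} treat vertex cover and the maximal problems. Section~\ref{sec:upper} gives the algorithms.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $\mu(G)$ is the size of a maximum matching of $G$. Asymptotic notation refers to $\Delta\to\infty$, and \emph{with high probability} means with probability $1-o(1)$. A \emph{port} is a position in an adjacency list.

\begin{definition}[$k$-round LCA]\label{def:lca}
The input graph has $n$ vertices, distinct identifiers from $[n^2]$, and degrees at most $\Delta$. The LCA knows $n$ and $\Delta$, and uses the same random tape for all prompts. Initially it has \emph{discovered} the prompted vertex, or both endpoints of the prompted edge. It sees the identifier and degree of every discovered vertex.

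In each of $k$ rounds, it submits a list of instructions $(a,b)$. Here $a$ points to a discovered vertex or to the result of an earlier instruction in the same list. The result of $(a,b)$ is the neighbor of that vertex at port $b$, or $\bot$ if there is none. The results are revealed, and become discovered, after the whole list is submitted. The \emph{query complexity} $Q$ is the maximum total number of instructions.
\end{definition}

For $k=1$ this is the model of \cite{ABGS25}. An LCA \emph{succeeds} if its answers to all prompts form a solution of the required quality. We assume nothing about its answers when it fails.

\section{The Construction}\label{sec:construction}

We first define blueprints, which describe clusters of vertices and the degrees between them. We then give two specific blueprints and explain how a blueprint becomes a random graph.

\subsection{Ranks and Blueprints}

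Fix integers $c\ge2$ and $L$ with $c^L\le\Delta$. A \emph{label} is an element of $\{0,\dots,L\}$, and a \emph{random label} $\lambda$ satisfies $\Pr[\lambda\ge i]=c^{-i}$ for $0\le i\le L$. Set
\[
D=(\Delta/3)^{10/11},\qquad \beta=D^{-1/10},\qquad d_i=\tfrac D2\Pr[\lambda=i].
\]

\begin{definition}[Rank and report]
A \emph{word} is a finite sequence of labels. Its \emph{rank} $r(w)$ is the largest $r$ such that $w$ has a subsequence $\lambda_r,\dots,\lambda_1$, in this order, with $\lambda_i\ge i$ for all $i$. Equivalently, the empty word has rank $0$, and
\[
r(\lambda w)=r(w)+1\ \text{ if }\lambda>r(w),\qquad r(\lambda w)=r(w)\ \text{ otherwise}.
\]
The \emph{report} of the empty word is empty, and $\rep(\lambda w)$ is $\min\{\lambda,r(w)+2\}$ followed by $\rep(w)$. The \emph{$\ell$-truncation} of a label $\lambda$ is $\min\{\lambda,\ell+1\}$.
\end{definition}

The following facts are immediate from the recurrences.

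\begin{observation}\label{obs:report}
(a) The report $\rep(w)$ determines $r(w)$. Together with a word $w'$, it determines $\rep(w'w)$. (b) The $\ell$-truncations of the labels of $w$ determine whether $r(w)\ge\ell$. If $r(w)<\ell$, they determine $\rep(w)$.
\end{observation}

\begin{definition}[Blueprint]
A \emph{blueprint} has a set $X$ of \emph{ordinary} clusters and a \emph{dummy} cluster $\partial$. The clusters have masses $\pi(x)\ge1/\Delta$ that sum to $1$, with $\pi(\partial)=\beta$. There is also a rule $F(x,\lambda,\sigma)\in X\cup\{\partial\}$, where $x\in X$, $\lambda$ is a label, and $\sigma\in[0,1]$ is a \emph{seed}.

A \emph{step} from $x\in X$ is \emph{killed} with probability $1/2$, in which case it goes to $\partial$. Otherwise it goes to $F(x,\lambda,\sigma)$ for a random label and an independent uniform seed. Let $d(x,y)$ be $D$ times the probability that a step from $x$ goes to $y$. For $x,y\in X$, we require that $d(x,y)$ is either $0$ or at least $1$, and that
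\begin{equation}\label{eq:rev}
\pi(x)d(x,y)=\pi(y)d(y,x).
\end{equation}
We define $d(\partial,x)$ by the same equation, and set $d(\partial,\partial)=0$.
\end{definition}

The total degree $\sum_y d(x,y)$ equals $D$ for $x\in X$, and lies in $[D^{1.1}/3,D^{1.1}]$ for $x=\partial$. So degrees reveal only whether a vertex is a dummy. For a word $w$ and a sequence $\sigma$ of as many seeds, let $o(x,w,\sigma)$ indicate whether applying $F$ along $w$ and $\sigma$, starting at $x$, ever reaches $\partial$. Put $o(\partial,w,\sigma)=1$.

\begin{definition}[Graded blueprints]
Write $x\approx_r y$ if $o(x,w,\sigma)=o(y,w,\sigma)$ for all $w$ of rank at most $r$ and all $\sigma$. The blueprint is \emph{graded} if $F(x,\lambda,\sigma)\approx_r F(x,\lambda',\sigma)$ whenever $r\ge0$ and $\lambda,\lambda'\ge r+2$.
\end{definition}

\begin{claim}\label{clm:report}
In a graded blueprint, $o(x,w,\sigma)$ depends on $w$ only through $\rep(w)$.
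\end{claim}
\begin{proof}
We use induction on the length. Suppose $\lambda w$ and $\lambda'w'$ have the same report. Then so do $w$ and $w'$, and by induction we may assume $w'=w$. Either $\lambda=\lambda'$, or both are at least $r(w)+2$. In the second case, they lead to clusters that $w$ does not distinguish.
\end{proof}

\subsection{The Layered Blueprint}

This blueprint is used for the approximation problems. Set
\[
\eta=\log^{-3}\Delta,\qquad c=\lceil\log^4\Delta\rceil,\qquad L=\lfloor0.9\log_cD\rfloor,
\]
so that $L=\Theta(\log\Delta/\log\log\Delta)$ and $d_L=D^{0.1+o(1)}$. The ordinary clusters are $1<2<\dots<L<\top$, and we identify $\partial$ with $0$. The masses satisfy $\pi(j)=\eta\,\pi(\top)$ for $1\le j\le L$. The clusters other than $\top$ thus have total mass $O(1/\log^2\Delta)$.

The rule is $F(x,\lambda,\sigma)=\lambda$, with two exceptions.
\begin{enumerate}
\item If $x=j\le L$ and $\lambda=j-1$, then with probability $1/2$ over the seed, the step goes instead to a cluster drawn from a distribution $\nu_j$ on $\{j,\dots,L,\top\}$.
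\item In the \emph{matching variant} only, $F(\top,L,\sigma)=\top$. The \emph{cover variant} has no such exception.
\end{enumerate}
For $y>j\ge1$, the value $d(y,j)$ does not depend on these distributions. It equals $d_j$, except that $d(j+1,j)=d_j/2$ for $j<L$, and $d(\top,L)=0$ in the matching variant. With $d_\top=0$, define
\[
\nu_j(y)=\frac{2}{d_{j-1}}\left(\frac{\pi(y)}{\pi(j)}\,d(y,j)-d_y\right)\qquad\text{for }y>j,
\]
and put the remaining probability on $j$. Since $d_{i+1}\le d_i/(c-1)$, these numbers are nonnegative and sum to at most $2(L+1/\eta)/(c-1)\le1$. Moreover, $d(j,y)=d_y+\frac12d_{j-1}\nu_j(y)$ for $y>j$, which gives \eqref{eq:rev}.

\begin{claim}\label{clm:layered}
For $0\le r\le L-2$, any two clusters $x,y\ge r+2$ satisfy $x\approx_r y$. The blueprint is graded.
\end{claim}
\begin{proof}
We use induction on the length of the word, for all $r$ at once. The empty word distinguishes no ordinary clusters. Consider a word $\lambda w$ of rank at most $r$. If $\lambda\le r$, neither exception applies, and both $x$ and $y$ move to cluster $\lambda$. If $\lambda\ge r+1$, then $r(w)\le r-1$, and both move to clusters that are at least $r+1$, so induction applies. The blueprint is graded because $F(x,\lambda,\sigma)\ge\lambda$ always holds.
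\end{proof}

\subsection{The Unfolded Blueprint}\label{sec:unfolded}

This blueprint is used for the maximal problems. Set $c=2$ and $L=\lfloor\frac1{200}\log D\rfloor$. All ordinary clusters have the same mass, and the rule ignores the seed, so we write it as $x\tau_\lambda$. Each $\tau_i$ will be an involution of $X$, except that $\tau_0$ sends some clusters to $\partial$ and is an involution of the rest. This gives \eqref{eq:rev}.

A \emph{gadget of order $j$} consists of sets $A\subseteq B\subseteq X$ and an injection $\phi:A\to B$ such that:
\begin{enumerate}
\item every $\tau_i$ maps $B$ into $B\cup\{\partial\}$, and fixes $B$ pointwise if $i>j$;
\item $x\approx_{j-1}\phi(x)$ for all $x\in A$. This is vacuous for $j=0$.
\end{enumerate}
We start with two clusters $g$ and $h$. We set $g\tau_0=\partial$, and let all other labels fix $g$ and all labels fix $h$. The gadget of order $0$ is $B=\{g,h\}$, $A=\{g\}$, $\phi(g)=h$.

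For each gadget of order $j\le L-2$, we add a set $M$ of new clusters. It contains four copies $z_1^+,z_1^-,z_2^+,z_2^-$ of every $z\in B$, connected as follows.
\begin{itemize}
\item \emph{Unfold.} For $i\le j$, $\tau_i$ sends $z_a^\pm$ to $(z\tau_i)_a^\mp$, or to $\partial$ if $z\tau_i=\partial$.
\item \emph{Mix.} For every $x\in A$, $\tau_{j+1}$ swaps $x_1^+$ and $\phi(x)_2^+$.
\end{itemize}
In all other cases, $\tau_i$ fixes the new cluster. The gadget has four \emph{children} of order $j+1$ on the set $B\cup M$. They are given by the injections
\[
x\mapsto x_1^+\ \ (x\in A),\qquad y\mapsto y_2^+\ \ (y\in\phi(A)),\qquad z_1^+\mapsto z_1^-\ \ (z\in B),\qquad z_2^+\mapsto z_2^-\ \ (z\in B).
\]
The construction stops at order $L-1$. There are $4^j$ gadgets of order $j$, each with $|B|=2\cdot5^j\le5^L$. Hence $|X|\le20^L$ and $\pi(x)\ge D^{-0.022}$. The label $L$ fixes every cluster.

\begin{claim}\label{clm:unfolded}
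At a gadget of order $j$, every copy satisfies $z_a^\pm\approx_j z$. Hence its children are gadgets. The blueprint is graded.
\end{claim}
\begin{proof}
We use induction on the length of a word $\lambda w$ of rank at most $j$. Unless the first step is a mixing swap, it takes $z_a^\pm$ to a copy of $z\tau_\lambda$, or takes both $z_a^\pm$ and $z$ to $\partial$, and we are done. In a mixing swap, $\lambda=j+1$, so $r(w)\le j-1$. The swap exchanges copies of $x$ and $\phi(x)$, while $\tau_{j+1}$ fixes $x$ and $\phi(x)$ themselves. The word $w$ distinguishes none of these four clusters, by induction and because $x\approx_{j-1}\phi(x)$.

For the last assertion, it suffices to show that $y\tau_i\approx_{i-2}y$ for all $y\in X$ and $i\ge2$. This is clear when $\tau_i$ fixes $y$. For a new cluster and $i\le j$, it is inherited from $B$ through the first assertion. For a mixing swap, it follows from $x_1^+\approx_j x\approx_{j-1}\phi(x)\approx_j\phi(x)_2^+$.
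\end{proof}

\subsection{Final Construction}

\begin{definition}[Input distribution]\label{def:input}
Each cluster $x$, including $\partial$, becomes a set $V_x$ of $\pi(x)n$ vertices; we ignore rounding. Distinct vertices $u\in V_x$ and $v\in V_y$ are joined independently with probability $d(x,y)/|V_y|$, which is symmetric by \eqref{eq:rev}. Identifiers and the orders of the adjacency lists are uniformly random.
\end{definition}

We will always have $n\le2^{O(\log^2\Delta)}$. By the Chernoff bound, with high probability the maximum degree is at most $\Delta$, and every vertex of $V_x$ has $(1\pm o(1))d(x,y)$ neighbors in $V_y$ whenever $d(x,y)\ge d_L$. Larger values of $n$ are handled by adding isolated vertices.

In each lower bound, we first fix the random tape so that the LCA succeeds with constant probability over the input distribution. Then some graph on which it succeeds also has all the high-probability properties that we establish.

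\section{Maximum Matching Lower Bound}\label{sec:matching}

Consider a deterministic algorithm that is prompted with an ordered edge and accepts or rejects it. For $x,y\in X$ with $d(x,y)>0$, define its \emph{acceptance rate}
\[
f(x,y)=\frac{|\{(u,v)\in V_x\times V_y:\ uv\text{ is an edge and }(u,v)\text{ is accepted}\}|}{|V_x|\,d(x,y)}.
\]
All of our lower bounds rest on the following lemma. Put
\[
E(m,k)=\max\left\{m,\ \frac{m^2}{1024\log 2k}\right\}.
\]

\begin{lemma}[Indistinguishability]\label{lem:main}
Take a graded blueprint, $1\le m\le L$, and $\Delta^{-2}\le\zeta\le1/2$. Suppose that the algorithm uses $k$ rounds and $Q$ queries, where $(Q/\zeta)^5\le c^{E(m,k)}$. Let $n=(Q\Delta)^C$ for a large absolute constant $C$. Then, with high probability,
\[
|f(x,x')-f(y,y')|\le8\zeta
\]
whenever $x\approx_{m-1}y$, $x'\approx_{m-1}y'$, and both rates are defined.
\end{lemma}

We derive the lower bound for matching first.

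\begin{proof}[Proof of the matching lower bound in Theorem~\ref{thm:approx}]
Use the matching variant of the layered blueprint, with
\begin{equation}\label{eq:params}
m=L-2,\qquad\zeta=D^{-0.11},\qquad Q=\lfloor c^{E(m,k)/20}\rfloor.
\end{equation}
Since $c^m=D^{0.9-o(1)}$, the hypothesis of Lemma~\ref{lem:main} holds, and $Q=\Delta^{\Theta(1+L/\log2k)}$. By Claim~\ref{clm:layered}, $\top\approx_{m-1}L-1$.

Suppose that an LCA with $Q$ queries outputs a matching. At most $|V_{L-1}|$ of its edges meet $V_{L-1}$, so $f(\top,L-1)\le\eta/d_{L-1}$. The lemma gives $f(\top,\top)\le\eta/d_{L-1}+8\zeta$. As $d(\top,\top)=d_L\le d_{L-1}$, the output has at most $n(\eta+8\zeta d_L)$ edges inside $V_\top$. It has $O(n/\log^2\Delta)$ other edges, so its size is $O(n/\log^2\Delta)$. On the other hand, $G[V_\top]$ has $\Omega(nd_L)$ edges and maximum degree $O(d_L)$, so $\mu(G)=\Omega(n)$. The output is therefore not a $(\log\Delta)$-approximation.
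\end{proof}

We now prove Lemma~\ref{lem:main}. We analyze a search game on a tree, and then reduce the exploration of $G$ to that game.

\subsection{A Search Game}

Consider an infinite rooted tree in which every node has infinitely many children. Every non-root node independently receives a random label and is independently killed with probability $1/2$. A node is \emph{live} if neither it nor any ancestor is killed. Its \emph{word} lists the labels on the path from the root down to it. Its rank and report are those of its word.

A \emph{player} has private randomness and plays finitely many rounds. In each round it \emph{names} finitely many new nodes, so that the named nodes and the root remain closed under taking parents. It then learns which named nodes are live, and the reports of those that are.

\begin{lemma}\label{lem:game}
A $k$-round player that names at most $Q$ nodes names a live node of rank at least $m\ge1$ with probability at most $Q\,c^{-E(m,k)}$.
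\end{lemma}

Fix an integer $s\ge128$, and let $\alpha=\lfloor\frac12s^2\log c\rfloor$. The \emph{cost vector} $b=(b_t)$ of a player lists the expected number of nodes it names in each round $t$. Define
\[
\|b\|=\Big(\sum_t b_t^{1/\alpha}\Big)^{\alpha}.
\]
We have $\|b\|\ge\sum_tb_t$. By the reverse Minkowski inequality, $\|b+b'\|\ge\|b\|+\|b'\|$ for nonnegative vectors.

A player \emph{hits} a set $\mE$ of nonempty words if it names a live node whose word is in $\mE$. Let $\theta(\mE)$ be the least number such that every player hits $\mE$ with probability at most $\theta(\mE)\|b\|$. Then $\theta(\mE)\le1$, and $\theta$ is monotone and subadditive. For $m\ge1$, let $\mR_m$ be the set of words of rank at least $m$, and let $\theta_m=\theta(\mR_m)$. Put $\theta_0=1$.

\begin{definition}[Gates]
For $\ell\ge1$, an \emph{$\ell$-gate} is a prefix-free set $\mG$ of nonempty words with the following property. A sequence of independent random labels, conditioned on any values of their $\ell$-truncations, has a prefix in $\mG$ with probability at most $2^{-\alpha}$. The \emph{$0$-gate} is the set of all words of length $\alpha$.
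\end{definition}

We write $\mG\mE$ for the set of concatenations of a word of $\mG$ and a word of $\mE$. The next claim is the cut described in the overview.

\begin{claim}\label{clm:gate}
For every $\ell$-gate $\mG$, every $\mE$, and every $0<\epsilon\le1$,
\[
\theta(\mG\mE)\le\epsilon^\alpha\theta_\ell+(1-\epsilon/2)^\alpha\,\theta(\mE).
\]
\end{claim}
\begin{proof}
Fix a player and put $S=\sum_tb_t^{1/\alpha}$. Let $t^*$ be the first round with $\sum_{t\le t^*}b_t^{1/\alpha}\ge\epsilon S$. Modify the player so that it quits after any round $t<t^*$ in which it names a live node of rank at least $\ell$. For $\ell=0$, it quits after any round $t<t^*$ in which it names a node at all. Applying the definition of $\theta_\ell$ to the first $t^*-1$ rounds shows that it quits with probability at most $\theta_\ell(\epsilon S)^\alpha=\epsilon^\alpha\theta_\ell\|b\|$.

Call a node a \emph{door} if it is live and its word is in $\mG$. Let $b'_t$ be the expected number of nodes strictly below a door that the modified player names in round $t$. Clearly $b'_t\le b_t$. We show that
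\begin{equation}\label{eq:thin}
b'_t\le2^{-\alpha}b_t\qquad\text{for }t\le t^*.
\end{equation}
Suppose $\ell\ge1$. Condition on the private randomness, all kills, and the $\ell$-truncations of all labels. By Observation~\ref{obs:report}(b) and induction on the round, this determines every node named up to and including round $t^*$. Each such node lies below a door with conditional probability at most $2^{-\alpha}$. Now suppose $\ell=0$. A player that names nodes in a round $t\le t^*$ has named none before, so its choice is independent of the tree. A fixed node has a live ancestor at depth $\alpha$ with probability at most $2^{-\alpha}$. This proves \eqref{eq:thin}, and consequently
\[
\sum_t(b'_t)^{1/\alpha}\le S-\frac12\sum_{t\le t^*}b_t^{1/\alpha}\le(1-\epsilon/2)S.
\]

For each node $g$, define a player on the subtree rooted at $g$. It treats the labels and kills of all nodes that are not strict descendants of $g$ as private randomness. If $g$ is not a door, it does nothing. Otherwise it simulates the modified player and names the same nodes below $g$. By Observation~\ref{obs:report}(a), it can supply all the feedback that the simulation needs. Let $b^g$ be its cost vector. Since $\mG$ is prefix-free, $\sum_gb^g=b'$.

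If the modified player hits $\mG\mE$, then one of these players hits $\mE$. This has probability at most
\[
\theta(\mE)\sum_g\|b^g\|\le\theta(\mE)\|b'\|\le(1-\epsilon/2)^\alpha\theta(\mE)\|b\|.
\]
Adding the probability of quitting completes the proof.
\end{proof}

Applying the claim $N$ times gives
\begin{equation}\label{eq:iterate}
\theta(\mG^N\mE)\le N\epsilon^\alpha\theta_\ell+e^{-N\alpha\epsilon/2}\,\theta(\mE).
\end{equation}

We use the following gates. For $\ell\ge1$ and $u\ge s$, let $\mG(\ell,u)$ consist of the words that contain exactly $s$ labels above $\ell+u$, end with such a label, and contain at most $c^{u/2}$ labels above $\ell$. This set is prefix-free. The $\ell$-truncations determine the first $\lfloor c^{u/2}\rfloor$ positions with labels above $\ell$. Each of these labels independently exceeds $\ell+u$ with conditional probability at most $c^{-u}$. So a prefix lies in $\mG(\ell,u)$ with conditional probability at most $(c^{u/2}c^{-u})^s\le c^{-s^2/2}\le2^{-\alpha}$. Thus $\mG(\ell,u)$ is an $\ell$-gate.

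A long word may contain so many moderately large labels that it avoids any one of these gates. The next proof shows that such a word passes through many gates of a lower level instead.

\begin{claim}\label{clm:theta}
For all $m\ge0$, we have $\theta_m\le\Theta_m:=2^{\alpha(1-m/(4s))}$.
\end{claim}
\begin{proof}
This is trivial for $m\le4s$. Let $m>3s$, and assume the bound for all indices below $m+s$. We prove it for $m+s$.

A word of rank at least $m+s$ can be written as $w_1w_2$, where $w_1$ contains at least $s$ labels above $m$ and $w_2\in\mR_m$. The set $\mR_m$ is closed under prepending labels. So if $w_1$ has a prefix in $\mG^N$, then $w_1w_2\in\mG^N\mR_m$. Call $w_1$ \emph{$u$-heavy} if more than $c^{u/4}$ of its labels exceed $m-u$.

\emph{Case 1: $w_1$ is not $s$-heavy.} Then it has a prefix in $\mG(m-s,s)$. Claim~\ref{clm:gate} with $\epsilon=1/2$ shows that these words contribute at most
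\[
2^{-\alpha}\Theta_{m-s}+(3/4)^\alpha\Theta_m=\Big(2^{-\alpha/2}+\big(\tfrac34\cdot2^{1/4}\big)^\alpha\Big)\Theta_{m+s}\le2\cdot0.9^\alpha\,\Theta_{m+s}
\]
to $\theta_{m+s}$.

\emph{Case 2: $w_1$ is $s$-heavy.} Let $u=js$ be the first of $s,2s,4s,\dots$ such that $2u\ge m$ or $w_1$ is not $2u$-heavy. Then $w_1$ is $u$-heavy. Put $N=16^j$. Since $s\ge128$,
\[
c^{u/4}\ge c^{js/8}\cdot c^{s/8}\ge16^j\cdot s^2\log c\ge N\alpha\ge Ns.
\]
If $2u<m$, then $w_1$ has at least $Ns$ labels above $m-u$ and at most $c^{u/2}$ labels above $m-2u$. It therefore has a prefix in $\mG(m-2u,u)^N$. If $2u\ge m$, then $w_1$ has length at least $N\alpha$, so it has a prefix in the $N$-th power of the $0$-gate.

In both situations the gate depends only on $j$, and its level $\ell$ satisfies
\[
\theta_\ell\le\Theta_{m-2u}=2^{\alpha(2j+1)/4}\Theta_{m+s}\le2^{3\alpha j/4}\Theta_{m+s}.
\]
By \eqref{eq:iterate} with $\epsilon=4^{-j}$, the words with this value of $j$ contribute at most
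\[
\Big(2^{4j-2\alpha j+3\alpha j/4}+e^{-\alpha4^j/2}\,2^{\alpha/4}\Big)\Theta_{m+s}\le2\cdot2^{-\alpha j}\,\Theta_{m+s}.
\]
Finally, $2\cdot0.9^\alpha+2\sum_{j\ge1}2^{-\alpha j}<1$, so $\theta_{m+s}\le\Theta_{m+s}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
To reach rank $m$, the player must name a node with label at least $m$. The label of a newly named node is independent of the past, so this has probability at most $Qc^{-m}$. This proves the lemma when $m\le1024\log2k$.

Otherwise, take $s=\lfloor m/(8\log2k)\rfloor\ge128$. We have $\|b\|\le k^\alpha Q$ and $\alpha\ge\frac14s^2\log c$. By Claim~\ref{clm:theta}, the probability is at most
\[
Q\,2^{\alpha(\log2k-m/(4s))}\le Q\,2^{-\alpha m/(8s)}\le Q\,c^{-sm/32}\le Q\,c^{-m^2/(512\log2k)}.\qedhere
\]
\end{proof}

\subsection{From the Graph to the Game}\label{sec:reduction}

For $x,x'\in X$, let $\mathbb T(x,x')$ be the following random tree. It starts with an edge between two roots, in clusters $x$ and $x'$. A vertex in cluster $y$ has a Poisson number of children with mean $\sum_zd(y,z)$, conditioned to be within a factor of $2$ of this mean. Each child is independently in cluster $z$ with probability proportional to $d(y,z)$. Identifiers are independent and uniform, and adjacency lists are in random order. Every vertex has between $D/2$ and $\Delta-1$ children.

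Let $\bar f(x,x')$ be the probability that the algorithm accepts the root edge of $\mathbb T(x,x')$. On views that cannot arise from a legal input, we extend the algorithm arbitrarily within its round and query bounds. As in \cite{BRR23,ABGS25}, the first step is that the algorithm is unlikely to see a cycle in $G$.

\begin{claim}\label{clm:local}
With high probability, $|f(x,x')-\bar f(x,x')|\le\Delta^{-2}$ whenever $d(x,x')>0$.
\end{claim}
\begin{proof}
Fix one pair, or two vertex-disjoint pairs, in $V_x\times V_{x'}$, and condition on their being edges. Run the algorithm on them, exposing the whole adjacency list of every discovered vertex. This exposes $O(Q)$ lists. As long as all degrees are at most $\Delta$, it shows $O(Q\Delta)$ vertices.

All edge probabilities are at most $\poly(\Delta)/n$. So each list contains a previously unknown edge to a vertex already seen with probability at most $Q\,\poly(\Delta)/n$. Its numbers of unseen neighbors in the clusters are independent binomials, within total variation distance $Q\,\poly(\Delta)/n$ of the corresponding Poisson variables. Conditioning the degree costs $e^{-\Omega(D)}$ per list. Making the identifiers independent costs $Q^2\poly(\Delta)/n$ in total. Hence the executions can be coupled with executions on independent copies of $\mathbb T(x,x')$, with error
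\[
\xi=Q^2\poly(\Delta)/n+Qe^{-\Omega(D)}.
\]
Since $Q\le c^{L^2}\le2^{\log^2\Delta}$, a large $C$ makes $\xi$ smaller than any desired constant power of $1/\Delta$.

Let $N=|V_x|d(x,x')\ge n/\Delta$. The number of accepted pairs has mean $(\bar f(x,x')\pm O(\xi))N$. Its variance is $O(\xi N^2+N\Delta)$, where the second term accounts for pairs that share a vertex. Chebyshev's inequality and a union bound over the at most $\Delta^2$ pairs of clusters prove the claim.
\end{proof}

A walk that enters a dummy vertex may later find its way back, and its route then depends on which vertices are dummies. The next claim lets us control this. The subtree of a vertex is \emph{fresh} if nothing about it has been exposed except the cluster of that vertex.

\begin{claim}\label{clm:trap}
A walk that starts at a non-root vertex $z$ with a fresh subtree, and follows a fixed finite sequence of ports, reaches the parent of $z$ with probability at most $1/2$.
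\end{claim}
\begin{proof}
We use induction on the length of the sequence. Consider the first two distinct ports that the walk uses at $z$. Each leads to the parent with conditional probability at most $2/D$. If neither does, the walk can reach the parent only after returning from the fresh subtrees of two different children. By induction, the total probability is at most $4/D+1/4\le1/2$.
\end{proof}

\begin{claim}\label{clm:couple}
If $x\approx_{m-1}y$, then $|\bar f(x,x')-\bar f(y,x')|\le3\zeta$ for every $x'\in X$. The same holds in the second coordinate.
\end{claim}
\begin{proof}
We generate the first side of the tree from the tree of the game. Give every node a seed and two independent sets of data. The \emph{ordinary data} consist of an identifier, a number of children, and a list order. The \emph{dummy data} consist of an entire subtree rooted at a dummy vertex, with its identifiers and list orders.

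The root is in cluster $x$. A child of an ordinary vertex gets its cluster by a step that uses the child's kill, label, and seed. It then uses its ordinary or its dummy data accordingly. The \emph{core} consists of the vertices on this side whose proper ancestors are all ordinary. Apart from the hidden cluster names, the resulting tree is determined by the data and by which core vertices are dummies.

Generate $\mathbb T(y,x')$ from the same randomness. The two executions agree unless the first one discovers a core vertex that is a dummy in exactly one of the trees. Such a vertex is live, and it has rank at least $m$ because $x\approx_{m-1}y$. It remains to show that the execution on $\mathbb T(x,x')$ discovers a live core vertex of rank at least $m$ with probability at most $3\zeta$.

\emph{Walks visit few new core vertices.} Fix a round, and call a core vertex \emph{new} if it was not discovered in an earlier round. Condition on the other side of the tree and on everything attached to the core vertices that are not new. The list of instructions is now fixed. Each instruction describes a walk from a discovered vertex along a fixed sequence of ports.

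When such a walk first enters a new core vertex, that vertex is killed with probability $1/2$, independently of the past. In that case, by Claim~\ref{clm:trap}, the walk never visits another core vertex with probability at least $1/2$. We use only that the product of these probabilities is at least $1/5$. Let $H=\lceil4\log(Q/\zeta)\rceil$. The walk visits more than $H$ new core vertices with probability at most $(4/5)^H\le\zeta/Q$. So, except with probability $\zeta$, no instruction in any round does so.

\emph{Simulation by a player.} The player samples the seeds, the data, and the other side of the tree privately. Given these, the walk of an instruction is determined by which of the successive new core vertices on it are dummies. The player tries every outcome for the first $H$ of them. It names all vertices encountered in these roles that it has not named before. There are fewer than $2^H$ of them per instruction, and the named set stays closed under parents.

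A core vertex that is not live is a dummy. For a live one, Claim~\ref{clm:report} tells the player whether it is a dummy. So the player can answer the whole round, unless some walk visits more than $H$ new core vertices, in which case it stops. It plays $k$ rounds and names at most $Q2^H\le2\zeta(Q/\zeta)^5$ nodes. Until it stops, it names every non-root core vertex that the algorithm discovers. By Lemma~\ref{lem:game}, it names a live node of rank at least $m$ with probability at most $2\zeta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Apply Claim~\ref{clm:couple} to each coordinate and Claim~\ref{clm:local} to each of the two rates. The total error is at most $6\zeta+2\Delta^{-2}\le8\zeta$.
\end{proof}

\section{Vertex Cover Lower Bound}\label{sec:vc}

\begin{proof}[Proof of the vertex cover lower bound in Theorem~\ref{thm:approx}]
Use the cover variant of the layered blueprint with the parameters \eqref{eq:params}. Now $V_\top$ is an independent set, so $G$ has a vertex cover of size $O(n/\log^2\Delta)$.

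Suppose that an LCA with $Q$ queries outputs a vertex cover. Accept an ordered edge $(u,v)$ if $u$ is in the output. Every edge between $V_\top$ and $V_{L-1}$ is accepted in at least one direction, so
\[
f(\top,L-1)+f(L-1,\top)\ge1-o(1).
\]
By Lemma~\ref{lem:main}, the two rates differ by $o(1)$. Hence $f(\top,L-1)\ge1/2-o(1)$. Every vertex of $V_\top$ has $(1\pm o(1))d_{L-1}$ neighbors in $V_{L-1}$, so the output contains a $1/2-o(1)$ fraction of $V_\top$. It is therefore not a $(\log\Delta)$-approximation.
\end{proof}

\section{Maximal Matching and Maximal Independent Set}\label{sec:maximal}

\subsection{Maximal Matching}

Use the unfolded blueprint, with $m=L-1$ and $\zeta=\Delta^{-2}$. There is a constant $0<\gamma<1$ such that $E(m,k)\ge20\log\Delta$ for all $k\le k_0:=\lfloor\Delta^\gamma\rfloor$. For such $k$, Lemma~\ref{lem:main} applies with
\[
Q=\lfloor2^{E(m,k)/10}\rfloor=\Delta^{\Theta(\log\Delta/\log2k)},\qquad Q\ge\Delta^2.
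\]
We show that no LCA with this many queries outputs an almost maximal matching with constant probability. This also settles $k>k_0$. Indeed, an LCA with at most $k_0$ queries has at most $k_0$ nonempty rounds, so more than $k_0=\Delta^{\Omega(1)}$ queries are needed for every $k$.

Suppose that the output is an almost maximal matching. The rates $f(x,y)$ are then symmetric. Write $f(x)=f(x,x)$, which is defined because $\tau_L$ fixes $x$, and put $f(x,\partial)=0$. The fraction of $V_x$ that is matched to ordinary vertices is
\[
\Lambda(x)=\sum_{i=0}^Ld_i\,f(x,x\tau_i).
\]
Let $\epsilon=D^{-1/20}$.

\begin{claim}\label{clm:saturated}
With high probability over $G$, every almost maximal matching satisfies $1-2\epsilon\le\Lambda(x)\le1$ for all $x\in X$.
\end{claim}
\begin{proof}
A set of $\epsilon|V_x|$ vertices of $V_x$ spans at least $\epsilon^2|V_x|d_L/3\ge D^{0.8}n$ edges in expectation. By the Chernoff bound and a union bound over at most $2^n$ sets, every such set spans more than $n$ edges with high probability. An almost maximal matching leaves at most $n$ edges untouched, so it leaves fewer than $\epsilon|V_x|$ vertices of $V_x$ unmatched. At most $\beta n\le\epsilon|V_x|$ others are matched to dummies.
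\end{proof}

The \emph{discrepancy} of a gadget is $\big|\sum_{x\in A}\big(f(x)-f(\phi(x))\big)\big|$. Let $\delta_j$ be the largest discrepancy of a gadget of order $j$.

\begin{claim}\label{clm:discrepancy}
For $0\le j\le L-2$, we have $\delta_j\le6\delta_{j+1}+4\epsilon\,5^L/d_L$.
\end{claim}
\begin{proof}
Take a gadget of order $j$, and let $Z=\sum_{x\in A}f(x_1^+,\phi(x)_2^+)$ be the total rate on its mixing swaps. Consider the sum of $\Lambda(z_1^+)-\Lambda(z_1^-)$ over $z\in B$. Every label $i\le j$ joins $+$ copies to $-$ copies, so its terms cancel by the symmetry of $f$. The labels above $j$ have total weight $\sum_{i>j}d_i=2d_{j+1}$, and they are loops except for the mixing swaps. Therefore
\[
\sum_{z\in B}\big(\Lambda(z_1^+)-\Lambda(z_1^-)\big)=d_{j+1}\Big(Z-\sum_{x\in A}f(x_1^+)\Big)+2d_{j+1}\sum_{z\in B}\big(f(z_1^+)-f(z_1^-)\big).
\]
By Claim~\ref{clm:saturated}, the left side is at most $2\epsilon5^L$ in absolute value. The third child of the gadget bounds the last sum by $\delta_{j+1}$. The first child shows that $\sum_{x\in A}f(x_1^+)$ is within $\delta_{j+1}$ of $\sum_{x\in A}f(x)$. Hence
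\[
\Big|Z-\sum_{x\in A}f(x)\Big|\le3\delta_{j+1}+2\epsilon\,5^L/d_L.
\]
The same argument on the copies $z_2^\pm$ uses the other two children. It gives the same bound for $|Z-\sum_{x\in A}f(\phi(x))|$. Adding the two bounds proves the claim.
\end{proof}

\begin{proof}[Proof of the maximal matching lower bound in Theorem~\ref{thm:maximal}]
In a gadget of order $L-1$, we have $x\approx_{m-1}\phi(x)$. So Lemma~\ref{lem:main} gives $\delta_{L-1}\le8\zeta5^L$. Recall that $d_L=2^{-L-1}D$ and $60^L\le D^{0.03}$. Iterating Claim~\ref{clm:discrepancy} yields
\[
\delta_0\le30^L(8\zeta+\epsilon/d_L)=O(60^L\epsilon/D)=o(1/D).
\]
However, the two initial clusters satisfy $\Lambda(g)=\frac D4f(g)$ and $\Lambda(h)=\frac D2f(h)$. By Claim~\ref{clm:saturated}, $\delta_0=|f(g)-f(h)|=(2\pm o(1))/D$. This is a contradiction.
\end{proof}

\subsection{Maximal Independent Set}

Take the line graph of $G$, padded with isolated vertices to exactly $n\Delta$ vertices. Give it random identifiers and random list orders. Its maximum degree is at most $2\Delta$, and an almost maximal independent set in it is an almost maximal matching of $G$. So the MIS lower bound in Theorem~\ref{thm:maximal} follows from the argument above and the next claim.

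\begin{claim}
Lemma~\ref{lem:main} also holds for algorithms that make their queries to the line graph.
\end{claim}
\begin{proof}
In Claim~\ref{clm:local}, we expose the lists of both endpoints of every discovered edge, and the proof is unchanged. In Claim~\ref{clm:couple}, we identify each non-root vertex with the edge to its parent, and include the identifier and list order of that edge in its data. A walk in the line graph can then visit a vertex only if its parent has been discovered or visited before. The only point to check is that a walk entering a new core vertex is trapped below it with probability at least $1/5$.

Let $e$ be the edge from $z$ to its parent, and suppose that only the cluster and degree of $z$ are exposed in its subtree. We show by induction on the length that a fixed sequence of ports, started at a child edge of $z$, reaches $e$ with probability at most $1/2$. Expose list entries only when they are used, and let $J=\lceil\sqrt D\rceil$.

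Whenever the walk arrives at an edge at $z$ that it has not yet visited, that edge is uniform among the unvisited ones. So $e$ is among the first $J$ such arrivals with probability at most $J/(D/2-J)=o(1)$. At each newly visited child edge $zz'$, the next port either ends the walk or leads to a child edge of $z'$ with probability at least $D/(4\Delta)$. From there, by induction, the walk returns to $zz'$ with probability at most $1/2$. So there are more than $J$ arrivals with probability at most $(1-D/(8\Delta))^J=o(1)$. This completes the induction.

Finally, a new core vertex $z$ is killed with probability $1/2$. It then has at least $D^{1.1}/6$ children, while its parent has degree $O(D)$. So the next port ends the walk or leads to a child edge of $z$ with probability $1-o(1)$. Altogether, the walk is trapped with probability at least $1/4-o(1)\ge1/5$.
\end{proof}

\section{Upper Bounds}\label{sec:upper}

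We describe a process that builds an independent set $I$ in $T$ steps, and then show how to simulate it in few rounds. The process has a parameter $K$, which is at least a large absolute constant $K_0$. Its sparsification rule is a variant of the one in \cite{Gha22}. We include the analysis because we need it for growing $K$.

The tape supplies independent uniform numbers $\rho_t(v)\in[0,1]$ for all steps $t$ and vertices $v$. Each vertex has a probability $p_t(v)$, with $p_1(v)=1/K$, and is \emph{marked} at step $t$ if $\rho_t(v)\le p_t(v)$. For $a\le t$, let
\[
S_{a,t}(v)=\{u\in N(v):\ \rho_\tau(u)\le K^{\tau-a}p_a(u)\text{ for some }a\le\tau\le t\}.
\]
The vertex $v$ is \emph{free} at step $t$ if
\begin{enumerate}
\item[(i)] $|S_{a,t}(v)|\le K^{3(t-a)}$ for all $a\le t$;
\item[(ii)] no neighbor of $v$ is marked at step $t$; and
\item[(iii)] no neighbor of $v$ joined $I$ before step $t$.
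\end{enumerate}
A free vertex sets $p_{t+1}(v)=\min\{Kp_t(v),1/K\}$, and joins $I$ if it is marked. Every other vertex sets $p_{t+1}(v)=p_t(v)/K$. No vertex is ever removed from the process.

By (ii) and (iii), $I$ is independent. Probabilities change by a factor of at most $K$ per step. Hence $S_{a+1,t}(v)\subseteq S_{a,t}(v)\subseteq S_{a,t+1}(v)$ for $a<t$, and $S_{a,t}(v)$ contains every neighbor that is marked in steps $a,\dots,t$.

\begin{lemma}\label{lem:dominate}
If $T\ge100(2+\log_K\Delta)$, then each non-isolated vertex $v$ is outside $I\cup N(I)$ with probability $O(e^{-\Omega(T/K^8)})$.
\end{lemma}
\begin{proof}
Let $\mF_t$ be the randomness before step $t$, and let $P_t=\sum_{u\in N(v)}p_t(u)$. Given $\mF_t$, the event that a vertex $u$ is free at step $t$ is increasing in the numbers $\rho_t(\cdot)$ and does not depend on $\rho_t(u)$. Call $u$ \emph{likely} if this event has conditional probability at least $K^{-3}$. Call step $t$ \emph{golden} if $p_t$ sums to at least $K^{-5}$ over the likely neighbors of $v$.

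\emph{Golden steps.} In a golden step, some likely neighbor is marked with probability at least $K^{-5}/2$. By Harris's inequality, the first marked one in a fixed order is free with probability at least $K^{-3}$. So, except with probability $(1-K^{-8}/2)^{T/100}$, either a neighbor of $v$ joins $I$ or there are at most $T/100$ golden steps. Assume from now on that no neighbor joins.

\emph{Crowded steps.} In a step that is not golden,
\[
\Ex[P_{t+1}\mid\mF_t]\le P_t/K+K(K^{-5}+K^{-3}P_t)\le2P_t/K+K^{-4}.
\]
Call a step \emph{bad} if $P_{t+1}>\max\{P_t/\sqrt K,K^{-3}\}$. By Markov's inequality, a non-golden step is bad with conditional probability at most $3/\sqrt K$. So, except with probability $e^{-\Omega(T)}$, there are at most $2T/100$ bad steps in all.

The potential $\Phi_t=\max\{0,\log_K(K^3P_t)\}$ starts at no more than $T/100$. A bad step raises it by at most $1$, and any other step has $\Phi_{t+1}\le\max\{0,\Phi_t-1/2\}$. Call a step \emph{crowded} if $P_t>K^{-2}$, that is, if $\Phi_t>1$. It follows that at most $8T/100$ steps are crowded.

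\emph{Spoiled steps.} Let $X_{a,\tau}$ count the neighbors $u$ of $v$ with $\rho_\tau(u)\le K^{\tau-a}p_a(u)$. Then $\Ex[X_{a,\tau}\mid\mF_\tau]\le K^{\tau-a}P_a\le K^{2(\tau-a)}P_\tau$. Hence
\[
Y_\tau=\sum_{a\le\tau}\frac{X_{a,\tau}}{K^{3(\tau-a)}P_\tau}
\]
has conditional mean at most $2$. Say that $\tau$ \emph{spoils} a step $t\ge\tau$ if $Y_\tau>K^{1+t-\tau}$. It spoils at least $z$ steps with conditional probability at most $2K^{-z}$. For large $K$, the exponential moment of this number is at most $e^{1/20}$. So at most $T/10$ steps are spoiled, except with probability $e^{-T/20}$.

If step $t$ is neither crowded nor spoiled, then $P_\tau\le K^{t-\tau-2}$ for all $\tau\le t$, and
\[
|S_{a,t}(v)|\le\sum_{\tau=a}^tX_{a,\tau}\le\sum_{\tau=a}^tK^{3(\tau-a)+2(t-\tau)-1}<K^{3(t-a)}.
\]
This gives (i), and for $a=t$ it gives (ii). So $v$ is free in all but $0.18T$ steps. Every free step with $p_t(v)<1/K$ undoes the decrease from an earlier step that was not free. Thus $v$ is free with $p_t(v)=1/K$ in at least $T/2$ steps. The probability that there are this many such steps and $v$ is marked in none of them is at most $(1-1/K)^{T/2}$.
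\end{proof}

\begin{lemma}\label{lem:simulate}
If $T=hs$, then whether $v\in I$ can be determined with $2^{h-1}$ rounds and $\Delta^sK^{O(sT)}$ queries. The algorithm accesses the graph only by collecting balls of radius $s$.
\end{lemma}
\begin{proof}
Divide the steps into $h$ \emph{phases} of length $s$, and put $a_j=js+1$. The \emph{history} of a vertex records the steps in which it is free. We define a procedure $\Eval(v,i)$ that computes the history of $v$ through phase $i$.

Fix $i$, and let $0\le j<i$. Call a step $\tau$ of phase $i$ \emph{$j$-open} for a vertex $y$ if $|S_{a,\tau}(y)|\le K^{3(\tau-a)}$ for all $a\le a_j$. Let $N_j(y)$ be the union of $S_{a_j,\tau}(y)$ over the $j$-open steps $\tau$. These sets are nested in $\tau$, so $|N_j(y)|\le K^{3(i-j)s}$. Also, $N_j(y)\subseteq N_{j-1}(y)$. Let $U_j$ be the set of vertices reachable from $v$ by at most $s$ moves from a vertex $y$ to a member of $N_j(y)$. Then $|U_j|\le W^{i-j}$, where $W=K^{4s^2}$.

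The procedure spends one round collecting the ball of radius $s$ around $v$. This determines $U_0$, since $p_1$ is known. Then, for $j=1,\dots,i-1$ in turn, it calls $\Eval(y,j)$ for all $y\in U_{j-1}$ in parallel. If $\tau$ is $(j-1)$-open for $y$ and $a_{j-1}<a\le a_j$, then $S_{a,\tau}(y)\subseteq N_{j-1}(y)$. So these calls determine the $j$-open steps and the set $N_j(y)$ for every $y$ within $s-1$ moves of $v$. In particular, they determine $U_j$.

No further queries are needed. We show by induction on $e\le s$ that the history through step $\tau=(i-1)s+e$ is determined for every $y$ within $s-e$ moves of $v$ under $N_{i-1}$. The last calls give the case $e=0$. Let $e\ge1$. If $\tau$ is not $(i-1)$-open for $y$, then $y$ is not free at step $\tau$. Otherwise, the rest of (i), condition (ii), and the part of (iii) concerning phase $i$ involve only the histories of $N_{i-1}(y)$ through step $\tau-1$. A neighbor that joined $I$ in a phase $j<i$ lies in $S_{a_{j-1},\tau}(y)\subseteq U_{j-1}$, so a call to $\Eval(\cdot,j)$ has revealed this. The induction is complete.

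The numbers $R_i$ of rounds and $q_i$ of queries satisfy
\[
R_i\le1+\sum_{j<i}R_j,\qquad q_i\le2\Delta^s+\sum_{j<i}W^{i-j+1}q_j.
\]
Hence $R_i\le2^{i-1}$. Since $i-j+1\le2(i-j)$, we also get $q_i\le2\Delta^s(2W^2)^{i-1}$. For $i=h$, this is $\Delta^sK^{O(sT)}$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorems~\ref{thm:approx} and~\ref{thm:maximal}]
We will choose $K$ and $T$ with $T\log K=O(\log\Delta)$. Let $h=\min\{T,\lfloor\log2k\rfloor\}$, and round $T$ up to a multiple of $h$. Lemma~\ref{lem:simulate} then uses at most $k$ rounds and $\Delta^{O(1+T/\log2k)}$ queries. The same holds for the process on the line graph, whose balls of radius $s$ can be read from balls of radius $s+1$ in $G$.

For Theorem~\ref{thm:maximal}, take $K=K_0$ and $T=O(\log\Delta)$, so that the probability in Lemma~\ref{lem:dominate} is at most $1/(10\Delta)$. By Markov's inequality, the output is almost maximal with probability $0.9$. For matchings, run the process on the line graph, and put its isolated vertices directly into the output.

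For Theorem~\ref{thm:approx}, run the process on the line graph in the same way, with $K=\log^{1/9}\Delta$ and $T=O(\log\Delta/\log\log\Delta)$. Now $T/K^8\to\infty$, so the resulting matching touches each edge with probability $1-o(1)$. With high probability it touches all but $o(\mu(G))$ edges of a fixed maximum matching. It is then a $(2+o(1))$-approximation.

For vertex cover, run $J=O(\log\Delta)$ independent copies in parallel. Select every vertex that is matched in at least $J/3$ of them. This selects at most $6\mu(G)$ vertices. By the Chernoff bound, each edge is touched in at least $2J/3$ copies, and hence has a selected endpoint, with probability at least $1-\Delta^{-2}$. Output the selected vertices together with both endpoints of every edge that has no selected endpoint. Since $G$ has at most $2\Delta\mu(G)$ edges, this adds at most $4\mu(G)/\Delta$ vertices in expectation. The output is always a vertex cover, and it is a $7$-approximation with high probability.

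To answer a prompt $v$, it suffices to evaluate all copies on the at most $\Delta^2$ edges incident to neighbors of $v$. We run these evaluations in parallel and replace their first rounds by one ball of radius $s+3$ around $v$. So no additional round is needed.
\end{proof}

\end{document}
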